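# Infinitely many special Lagrangians in one Hamiltonian isotopy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thomas and Thomas–Yau conjectured that a Hamiltonian isotopy class in a Calabi–Yau manifold contains at most one special Lagrangian. This is known when Floer cohomology is unobstructed. We show that it is false in general. In every complex dimension $n\ge3$ we construct a compact manifold with holonomy $SU(n)$ in which one Hamiltonian isotopy class contains infinitely many compact connected embedded special Lagrangians. This persists under all small deformations of the Calabi–Yau structure.

## 1. Introduction

A Calabi–Yau structure $(\omega,\Omega)$ consists of a Kähler form and a holomorphic volume form of constant norm. On an oriented Lagrangian, $\Omega$ restricts to $e^{i\theta}$ times a positive volume form. The Lagrangian is *special* if its phase $\theta$ is constant.

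Thomas [Th, Conjecture 5.2] conjectured that a Lagrangian of Maslov class zero is Hamiltonian isotopic to a special Lagrangian exactly when it is stable, **and that this special Lagrangian is unique**. Uniqueness is also part of the Thomas–Yau conjecture [TY, Conjecture 7.3].

**Previous results.** All known global uniqueness theorems have an additional hypothesis.

* Thomas and Yau [TY, Theorem 4.3] proved uniqueness for connected spin Lagrangians with unobstructed Floer cohomology. Imagi [I], using a method from [IJO], extended this to immersed special Lagrangians defining isomorphic objects of the Fukaya category. Li [Li] gave a quantitative version.
* Solomon [So] proved uniqueness when the corresponding space of positive Lagrangians is geodesically connected. See also [SY].
* Lotay and Oliveira [LO] proved the circle-invariant form of Thomas's conjecture in Gibbons–Hawking four-manifolds.

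To my knowledge, no two distinct compact connected embedded special Lagrangians were previously known to be Hamiltonian isotopic.

**New results.** Fix $0<\eta<\pi/2$. Write $K\sim_\eta K'$ if a Hamiltonian isotopy carries $K$ to $K'$ through Lagrangians whose phases all stay within $\eta$ of one constant.

Say that a Calabi–Yau manifold has *property $P_\eta$* if it contains a smooth family $(S_s)_{s\in[-1,1]}$ of pairwise distinct compact connected embedded special Lagrangians such that
$$\{s: S_s\sim_\eta S_0\}\ \text{ is dense in }[-1,1].$$

**Theorem A.** *The flat torus $\mathbb C^3/\mathbb Z[i]^3$ has property $P_\eta$ for every $\eta$. The $S_s$ can be taken diffeomorphic to $(\Sigma\times S^1)\,\#\,T^3\,\#\,3(S^1\times S^2)$, where $\Sigma$ is a surface of genus $5$.*

**Theorem B.** *For every $n\ge3$ there is a simply connected projective $n$-fold $X_n$ such that, for every $\eta$, the following holds. The manifold $X_n$ has a Calabi–Yau structure with holonomy $SU(n)$, and this structure and all sufficiently $C^\infty$-close Calabi–Yau structures have property $P_\eta$.*

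So uniqueness fails for Ricci-flat metrics, for smooth embedded submanifolds, and for isotopies that are arbitrarily close to being special. A genericity assumption does not restore it.

In particular, unobstructedness cannot be removed from the Thomas–Yau theorem, and by that theorem our examples are obstructed. They do not contradict Joyce's reformulation [J], which concerns unobstructed Lagrangians. We make no claim about the existence half of the conjecture.

**Corollary C.**

1. *A connected component of Solomon's space of positive Lagrangians in a Hamiltonian orbit need not be geodesically connected.*
2. *The Hamiltonian orbit of a compact Lagrangian of Maslov class zero need not be $C^\infty$-closed, even if the Lagrangian is special.*

Ono [O] proved closedness for unobstructed Lagrangians of Maslov class zero. Part 2 shows that unobstructedness is needed there too.

**Method.** We use the idea of Hattori [H]. He builds special Lagrangians of equal phase from pieces that are holomorphic for *different* complex structures of a hyperkähler metric. He arranges that their intersection quiver is covered by cycles, and then applies Joyce's desingularization.

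We take two such pieces in $T^4$, multiply them by circles, and position them so that they nearly intersect along two circles. After gluing, the necks can be carried around either circle by a Hamiltonian isotopy. The two resulting monodromies act on McLean's moduli space with non-discrete orbits. This last mechanism is familiar from Chekanov's product tori [Ch], which have nonzero Maslov class. See [BCL] for a general study.

## 2. From monodromy to non-uniqueness

A path of Lagrangian immersions $f_\tau:N\to Y$ is *exact* if each $f_\tau^*(\iota_{\partial_\tau f_\tau}\omega)$ is exact. For embeddings of a closed manifold, the images of an exact path are carried along by a Hamiltonian isotopy supported near their union.

**Definition.** Let $N$ be a compact connected embedded special Lagrangian of phase $0$ in a Calabi–Yau manifold $(Y,\omega,\Omega)$, which need not be compact. Let $W\subset Y$ be a compact domain with smooth, possibly empty, boundary. We call $N$ *$\eta$-twistable in $W$* if there exist:

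* a nonzero class $\beta\in H^1(N;\mathbb R)$, and linearly independent classes $\gamma_1,\gamma_2\in H_1(N;\mathbb R)$ with $\beta(\gamma_1)=\beta(\gamma_2)=0$;
* for $j=1,2$, an exact path of embeddings $f^j_\tau:N\to\operatorname{int}W$ with $|\theta|<\eta$, starting at the inclusion, such that $f_1^j(N)=N$ and
$$(f_1^j)^*a=T_ja:=a+a(\gamma_j)\beta\qquad\text{for all }a\in H^1(N;\mathbb R).$$

**Proposition 1.** *Suppose $N$ is $\eta$-twistable in $W$. Let $(\omega',\Omega')$ be a Calabi–Yau structure on $W$, sufficiently $C^\infty$-close to $(\omega,\Omega)$, with $\omega'-\omega$ exact. Then $(\operatorname{int}W,\omega',\Omega')$ has property $P_\eta$, with compactly supported isotopies and with $S_s$ diffeomorphic to $N$.*

*Proof.* **Reduction.** Choose an open set $W_0\Subset\operatorname{int}W$ containing the images of both paths. The form $\omega'-\omega$ has a small primitive. Moser's argument then gives an embedding $W_0\to W$, close to the inclusion, that pulls $\omega'$ back to $\omega$. We may therefore work in $W_0$ and assume $\omega'=\omega$.

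Choose compactly supported Hamiltonian isotopies $\phi^j_\tau$ with $\phi^j_\tau(N)=f^j_\tau(N)$. The diffeomorphisms $\phi^j_1|_N$ and $f^j_1$ of $N$ are isotopic, so both induce $T_j$.

**Action on nearby Lagrangians.** Fix a Weinstein neighbourhood of $N$, with tautological form $\lambda_N$. Write $\Gamma_\sigma$ for the graph of a small closed 1-form $\sigma$. By compactness there are $\eta_0<\eta$ and $C^1$-balls $\mathcal V'\subset\mathcal V$ about $0$ in the space of closed 1-forms such that:

* for $\sigma\in\mathcal V$, the graph $\Gamma_\sigma$ has $|\theta|<\eta_0$;
* for $\sigma\in\mathcal V'$, every $\phi^j_\tau(\Gamma_\sigma)$ has $|\theta|<\eta_0$, and $\phi^j_1(\Gamma_\sigma)=\Gamma_{\sigma'}$ with $\sigma'\in\mathcal V$.

These phases refer to $\Omega$. For $\Omega'$ close to $\Omega$, the same Lagrangians have $\Omega'$-phase in $(-\eta,\eta)$.

The form $(\phi_1^j)^*\lambda_N-\lambda_N$ is closed near $N$ and pulls back to zero on $N$. Hence it is exact on a tubular neighbourhood. After shrinking $\mathcal V'$, integration over loops in $\Gamma_\sigma$ gives
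$$[\sigma]=T_j[\sigma'].\tag{1}$$

**Special representatives.** We use McLean's argument [M], with $\Omega'$ as a parameter. Put $\theta'=\arg\int_N\Omega'$, and let $\sigma^0_a$ be the harmonic representative of $a\in H^1(N;\mathbb R)$. The map
$$h\longmapsto \operatorname{Im}(e^{-i\theta'}\Omega')\big|_{\Gamma_{\sigma^0_a+dh}}$$
sends small elements of $C^{2,1/2}(N)/\mathbb R$ to $C^{0,1/2}$ top-degree forms of integral zero. At $(h,a,\Omega')=(0,0,\Omega)$ its derivative in $h$ is a nonzero multiple of the Laplacian, which is an isomorphism.

Apply the implicit function theorem and elliptic regularity. We obtain a ball $B$ about $0$ in $H^1(N;\mathbb R)$ and, for every $\Omega'$ close to $\Omega$, a smooth family $(\sigma_a)_{a\in B}$ in $\mathcal V'$ such that $[\sigma_a]=a$ and $N_a:=\Gamma_{\sigma_a}$ is special for $\Omega'$. The $N_a$ are pairwise distinct.

Suppose $a,T_ja\in B$. By (1), $\phi_1^j(N_{T_ja})$ is the graph of a form $\sigma'\in\mathcal V$ in the class $a$. The segment from $\sigma'$ to $\sigma_a$ lies in $\mathcal V$ and gives an exact path. Therefore
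$$N_{T_ja}\sim_\eta N_a.\tag{2}$$

**Density.** Choose a small $a$ such that $c_1=a(\gamma_1)$ and $c_2=a(\gamma_2)$ are rationally independent. Put $b=\max(|c_1|,|c_2|)$. We may assume $a+[-b,b]\beta\subset B$. Since $\beta(\gamma_j)=0$,
$$T_j(a+x\beta)=a+(x+c_j)\beta.$$

Every $x\in(\mathbb Zc_1+\mathbb Zc_2)\cap[-b,b]$ can be reached from $0$ by steps $\pm c_j$ without leaving $[-b,b]$. To see this, write $x$ as a sum of such steps. While steps of both signs remain, take a negative step when the current position is nonnegative, and a positive step otherwise. The remaining steps then move monotonically to $x$.

By (2), $N_{a+x\beta}\sim_\eta N_a$ for this dense set of $x$. Set $S_s=N_{a+sb\beta}$. ∎

## 3. Two special Lagrangians in the torus

In Sections 3–5, let $Y=\mathbb C^3/\mathbb Z[i]^3$, with
$$z_k=x_k+iy_k,\qquad \omega=\sum dx_k\wedge dy_k,\qquad \Omega=dz_1\wedge dz_2\wedge dz_3 .$$

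### The pieces

Let $p$ be the elliptic function on $E=\mathbb C/\mathbb Z[i]$ with simple zeros at $0,\frac12$, simple poles at $\frac i2,\frac{1+i}2$, and $p'(0)=1$. It exists by Abel's theorem. Comparing divisors gives
$$p(-u)=-p(u),\qquad p(\bar u)=\overline{p(u)},\qquad p(u+\tfrac12)=-p(u).\tag{3}$$
In the last identity the sign cannot be $+$, since $p$ would then descend to a function of degree one on a torus.

On the $(z_1,z_2)$-torus, use the hyperkähler-rotated coordinates
$$u=x_1+ix_2,\qquad v=y_2+iy_1 .$$
They satisfy
$$du\wedge dv=\operatorname{Im}(dz_1\wedge dz_2)+i(dx_1\wedge dy_1+dx_2\wedge dy_2).\tag{4}$$
For $\varepsilon>0$ define
$$\Sigma_\varepsilon=\{(u,v)\in E\times E:\ p(v)=i\varepsilon\,p(u)\text{ in }\mathbb P^1\},$$
$$L_\varepsilon=\Sigma_\varepsilon\times\{y_3=0\},\qquad F=\{y_1=x_2=x_3=0\}.$$

The curve $\Sigma_\varepsilon$ can be singular only where $u$ and $v$ are both critical points of $p$. The finitely many critical values lie in $\mathbb C^*$, so $\Sigma_\varepsilon$ is smooth for small $\varepsilon$. It has bidegree $(2,2)$, so it is ample, connected, and of genus $5$.

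By (4), $\omega$ and $\operatorname{Im}\Omega$ vanish on $L_\varepsilon$. They also vanish on $F$. Oriented by $\operatorname{Re}\Omega$, both are special Lagrangians of phase $0$. Their surface factors are holomorphic for different complex structures, whose Kähler forms are $\operatorname{Re}(dz_1\wedge dz_2)$ and $\operatorname{Im}(dz_1\wedge dz_2)$.

As $\varepsilon\to0$, $L_\varepsilon$ eventually lies in any given neighbourhood of
$$L_0=\{y_1\in\mathbb Z,\ y_2\in\tfrac12\mathbb Z,\ y_3=0\}\ \cup\ \{x_1\in\tfrac12\mathbb Z,\ x_2=\tfrac12,\ y_3=0\}.\tag{5}$$
The two sets here correspond to $p(v)=0$ and $p(u)=\infty$. Put $Z=L_0\cup F$.

### The intersection points

An ordered transverse pair of special Lagrangian 3-planes of equal phase is unitarily equivalent to $(\mathbb R^3,\operatorname{diag}(e^{i\varphi_k})\mathbb R^3)$ with $\varphi_k\in(0,\pi)$. Its *type* is $\frac1\pi\sum\varphi_k\in\{1,2\}$. Reversing the order exchanges the two types.

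**Lemma 2.** *$F$ and $L_\varepsilon$ meet transversally in four points, two of each type.*

*Proof.* On $F$, both $u=x_1$ and $v=y_2$ are real, so $p(u)$ and $p(v)$ are real and finite. The equation $p(v)=i\varepsilon p(u)$ forces both to vanish. Thus $x_1,y_2\in\{0,\frac12\}$, and all other coordinates are zero.

At these points $\Sigma_\varepsilon$ has tangent line $dv=im\,du$, where $m=\varepsilon p'(x_1)/p'(y_2)=\pm\varepsilon$. Each sign occurs twice. With $\mu=\arctan m$, the tangent planes are
$$TF=\mathbb R\oplus i\mathbb R\oplus i\mathbb R,\qquad TL_\varepsilon=e^{i\mu}\mathbb R\oplus e^{-i\mu}\mathbb R\oplus\mathbb R .$$
The angles are $(\mu,\frac\pi2-\mu,\frac\pi2)$ if $\mu>0$, and $(\pi+\mu,\frac\pi2-\mu,\frac\pi2)$ if $\mu<0$. Their sums are $\pi$ and $2\pi$. ∎

Hattori's quiver thus has two vertices, with two arrows in each direction.

### Two tubes

Put $v_1=0$ and $v_2=\frac12$. Each of the circles
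$$C_j=\{y_1=0,\ z_2=iv_j,\ z_3=0\},\qquad j=1,2,$$
contains two of the four intersection points. Let $r=1/100$, let $\rho$ denote distance to $C_j$, and put $U_j=\{\rho<9r\}$. These two tubes are disjoint.

Inside $U_j$ we write $y_2$ for $y_2-v_j$. Then $x_1\in\mathbb R/\mathbb Z$, and the other five coordinates are real-valued and vanish on $C_j$. In $U_j$, the sets $L_0$ and $F$ are respectively
$$P^+=\{y_1=y_2=y_3=0\},\qquad P^-=\{y_1=x_2=x_3=0\}.$$

Use coordinates $(x_1,\xi)$ on $P^\pm$, where $\xi=(x_2,x_3)$ on $P^+$ and $\xi=(y_2,y_3)$ on $P^-$. Identify $U_j$ with an open subset of $T^*P^\pm$, using the fibre coordinates $(y_1,y_2,y_3)$ and $(y_1,-x_2,-x_3)$ respectively. In both cases the tautological form differs from
$$\lambda=\sum y_k\,dx_k$$
by an exact form. Let $D^\pm=\{r\le|\xi|\le8r\}\subset P^\pm$.

**Definition.** Let $0<\delta\ll r$. A Lagrangian $K$ is *$\delta$-standard at $C_j$* if:

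* **(a)** $K$ contains the graphs of closed 1-forms $\alpha^\pm$ over $D^\pm$, with $\|\alpha^\pm\|_{C^1}<\delta$, and has no other points in the shell $\{2r\le\rho\le7r\}$;
* **(b)** $\int_{\ell_j^\pm}\lambda=0$, where $\ell_j^\pm$ is the lift to the $\pm$ graph of the circle $\{\xi=(4r,0)\}$, oriented by $x_1$.

We call the two graphs the *sheets*.

**Lemma 3.** *Given $\delta$, the union $L_\varepsilon\cup F$ is $\delta$-standard at $C_1$ and $C_2$ for all small $\varepsilon$. Moreover, there are 2-tori $Q_1,Q_2\subset L_\varepsilon\setminus F$ such that $Q_j$ meets $\ell_j^+$ once, transversally in $L_\varepsilon$, and misses the other three loops $\ell_k^\pm$.*

*Proof.* The sheet coming from $F$ has $\alpha^-=0$. Let $\psi$ be the local inverse of $p$ at $0$, which is odd. On $U_j$ the function $p(u)$ is bounded. So for small $\varepsilon$, the submanifold $L_\varepsilon$ is given there by
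$$v=v_j+(-1)^{j-1}\psi\bigl(i\varepsilon p(u)\bigr),\qquad y_3=0.\tag{6}$$
This proves (a).

By (3) and (6), the coordinate $y_1=\operatorname{Im}v$ changes sign under $x_1\mapsto x_1+\frac12$. Hence $\int_{\ell_j^+}\lambda=\int_0^1y_1\,dx_1=0$, proving (b).

Finally, $p$ has no poles on the circle $\{x_1=\frac14\}$. Define $Q_j$ by (6), with $x_1=\frac14$ and with $x_2,x_3$ arbitrary. ∎

## 4. Gluing

We use the following case of Joyce's theorem [J5, Theorem 9.7]. Its hypothesis is his balancing condition with all weights equal. Properties (i) and (ii) describe the construction that proves it; see [J3, Definition 6.2, Theorem 5.3 and §7].

**Theorem (Joyce).** *Let $L,F$ be compact connected embedded special Lagrangians of phase $0$ in a compact Kähler threefold with a holomorphic volume form. Suppose they meet transversally, with the same positive number of points of each type. For all small $t>0$ there are a compact connected Lagrangian $K^t$ and an embedded special Lagrangian $N^t$ of phase $0$ with these properties.*

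*(i) $K^t$ is the connected sum of $L$ and $F$ at all intersection points, formed with Lawlor necks. It agrees with $L\cup F$ outside balls about these points whose radii tend to $0$.*

*(ii) $N^t$ is the graph of an exact 1-form in a Lagrangian neighbourhood of $K^t$. Scaling this form gives an exact path $e_\tau$ from the inclusion to a diffeomorphism $e_1:K^t\to N^t$. This path moves points by a distance tending uniformly to $0$ with $t$.*

*(iii) $N^t\to L+F$ as currents.*

By Lemma 2, this applies to $L_\varepsilon$ and $F$. There are four necks, so
$$N^t\cong(\Sigma_\varepsilon\times S^1)\,\#\,T^3\,\#\,3(S^1\times S^2).$$

Let $\chi_j$ be a smooth function of $\rho$ on $U_j$, equal to $1$ for $\rho\le4r$ and to $0$ for $\rho\ge5r$. Extend it by zero to $Y$. On a closed Lagrangian that is $\delta$-standard at $C_j$, let $\beta_j^\pm$ be the class of the closed 1-form equal to $d\chi_j$ on the $\pm$ sheet and to $0$ elsewhere. Then
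$$\beta_j^++\beta_j^-=[d\chi_j]=0.\tag{7}$$

**Lemma 4.** *Fix $\delta$ and a neighbourhood of $Z$. Choose $\varepsilon$ small, and then $t$ small. Then $N=N^t$ lies in that neighbourhood and is $\delta$-standard at $C_1$ and $C_2$. Furthermore:*

1. *the classes $\gamma_1=[\ell_1^+]-[\ell_1^-]$ and $\gamma_2=[\ell_2^-]-[\ell_2^+]$ are linearly independent;*
2. *the class $\beta=\beta_1^+$ is nonzero, equals $-\beta_2^+$, and vanishes on $\gamma_1$ and $\gamma_2$.*

*Proof.* The statement about the neighbourhood follows from (5), (i) and (ii).

The $N^t$ are calibrated, so (iii) gives convergence of masses, and hence of varifolds. The limit has multiplicity one. By the monotonicity formula and Allard's regularity theorem [Al], the convergence is smooth away from the four intersection points. Together with Lemma 3, this gives condition (a) for $N$.

By (i), $K=K^t$ is $\delta$-standard. Let $\ell$ be one of its loops $\ell_j^\pm$. The loops $e_\tau(\ell)$ stay in $U_j$. Since $d\lambda=-\omega$ and the path is exact, $\int_{e_\tau(\ell)}\lambda$ is constant, and so equals $0$. The loop $e_1(\ell)$ is $C^0$-close to $\ell$. It therefore lies in the corresponding sheet of $N$, and is homotopic there to the loop $\ell_j^\pm$ of $N$. This proves (b).

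The map $e_1$ also identifies the classes $\beta_j^\pm$ of $K$ and $N$. Indeed, $\chi_j\circ e_1-\chi_j$ is supported in the interiors of the sheets, and its restriction to each sheet is a primitive for the difference of the corresponding representatives. So it suffices to prove 1 and 2 on $K$.

For small $t$, the tori $Q_1,Q_2$ lie in $K$. Their intersection matrix with $\gamma_1,\gamma_2$ is diagonal, with diagonal entries $\pm1$. This proves 1.

Consider the function on $K$ equal to $\chi_1+\chi_2$ on the part coming from $L_\varepsilon$, and equal to $1$ on the necks and on the part coming from $F$. It is smooth, and its differential represents $\beta_1^++\beta_2^+$. Hence $\beta_1^+=-\beta_2^+$.

Take a loop that runs in $L_\varepsilon$ from a neck in $U_1$ to a neck in $U_2$, and returns in $F$. The class $\beta_1^+$ takes the value $-1$ on it, so $\beta\neq0$. Finally, the representative of $\beta$ is exact on each sheet, so $\beta$ vanishes on every $\ell_j^\pm$. ∎

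## 5. Carrying the necks around a circle

**Lemma 5.** *Given $\eta$, the following holds for all small $\delta$. Let $N$ be a compact embedded special Lagrangian of phase $0$ that is $\delta$-standard at $C_j$. Then there is an exact path of embeddings $f_\tau:N\to Y$ with $|\theta|<\eta$, starting at the inclusion, such that $f_1(N)=N$ and*
$$f_1^*a=a+\bigl(a(\ell_j^+)-a(\ell_j^-)\bigr)\beta_j^+\qquad\text{for all }a\in H^1(N;\mathbb R).$$
*The path is constant outside $U_j$. If $N$ lies within distance $d<r$ of $Z$, then the path lies within distance $d+O(\delta)$ of $Z$.*

*Proof.* We drop the index $j$. Translation in $x_1$ is a circle action on $U$ that preserves $\omega$, $\Omega$, $\rho$ and $P^\pm$.

**Step 1: make the middle of each sheet invariant.** Let $\bar\alpha^\pm$ be the average of $\alpha^\pm$ under this action. Averaging preserves cohomology classes, so
$$\alpha^\pm-\bar\alpha^\pm=dh^\pm,\qquad \|h^\pm\|_{C^2}=O(\delta),$$
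where $h^\pm$ is normalized to vanish at a point.

Since $\bar\alpha^\pm$ is closed and invariant, Cartan's formula shows that $\bar\alpha^\pm(\partial_{x_1})$ is constant. This constant is $\int_{\ell^\pm}\lambda=0$. Hence $y_1=0$ on the graph of $\bar\alpha^\pm$.

Fix a cutoff $\kappa(|\xi|)$ supported in $(3r,6r)$ and equal to $1$ on $[\frac72r,\frac{11}2r]$. Replace the sheets by the graphs of
$$\alpha^\pm-\tau\,d(\kappa h^\pm),\qquad 0\le\tau\le1 .$$
This is an exact path. The moving parts are $O(\delta)$-close in $C^1$ to disjoint pieces of $P^+$ and $P^-$. They remain in the shell, which contains no other part of $N$. So for small $\delta$ the path consists of embeddings with $|\theta|=O(\delta)<\eta$.

Call its endpoint $N'$. Near the two collars that make up $N'\cap\{4r\le\rho\le5r\}$, the Lagrangian $N'$ is circle-invariant and satisfies $y_1=0$.

**Step 2: rotate.** For $0\le\tau\le1$, let $R_\tau$ replace $x_1$ by $x_1+\tau\chi$ and fix the other coordinates. Since $\chi$ is independent of $x_1$, this is a diffeomorphism of $Y$.

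The map $R_\tau$ is a translation on $\{\rho\le4r\}$ and the identity outside $\{\rho<5r\}$. It maps an invariant neighbourhood of each collar in $N'$ to itself. Thus $R_\tau(N')$ is embedded and is locally a translate of $N'$. In particular, it is Lagrangian with $|\theta|<\eta$.

The variation form of the path $R_\tau|_{N'}$ is
$$R_\tau^*\bigl(\iota_{\chi\partial_{x_1}}\omega\bigr)\big|_{N'}=\chi\,dy_1\big|_{N'}=d(\chi y_1)\big|_{N'} .$$
The last equality holds because $y_1=0$ on $N'\cap\operatorname{supp}d\chi$. So this path is exact. Since $x_1$ has period $1$, the map $R_1$ is the identity off the collars, and $R_1(N')=N'$.

**Step 3: compute the monodromy.** By averaging and cutting off as in Step 1, represent $a\in H^1(N';\mathbb R)$ by a closed form $\sigma$ that is invariant near the collars. On the $\pm$ collar, $\sigma(\partial_{x_1})$ is the constant $a(\ell^\pm)$, and
$$R_1^*\sigma=\sigma+\sigma(\partial_{x_1})\,d\chi .$$
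Elsewhere $R_1^*\sigma=\sigma$. Using (7),
$$R_1^*a=a+a(\ell^+)\beta^++a(\ell^-)\beta^-=a+\bigl(a(\ell^+)-a(\ell^-)\bigr)\beta^+ .$$

Now follow Step 1, then Step 2, then Step 1 in reverse, and reparametrize time smoothly. Step 1 identifies the classes $[\ell^\pm]$ and $\beta^\pm$ on $N$ and $N'$, so the resulting path has the stated monodromy.

For the last assertion, Step 1 moves points by $O(\delta)$, and Step 2 preserves the distance to $P^+\cup P^-$ inside $U$. ∎

**Proof of Theorem A.** Let $W$ be any compact smooth domain containing $Z$ in its interior. Choose $\delta$, then $\varepsilon$, then $t$ sufficiently small. By Lemmas 4 and 5, the two monodromies of $N=N^t$ are $a\mapsto a+a(\gamma_j)\beta$, and $N$ is $\eta$-twistable in $W$. Apply Proposition 1 with $(\omega',\Omega')=(\omega,\Omega)$. ∎

## 6. Holonomy $SU(n)$

### A flat orbifold

Let $A_n=\mathbb C/(\mathbb Z+3i\mathbb Z)\times E^{n-1}$, with the standard flat $\omega$ and $\Omega$. Define commuting involutions, each fixing the coordinates not displayed:
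$$g_2:(z_1,z_2)\mapsto\bigl(\tfrac12+i-z_1,\ \tfrac i2-z_2\bigr),$$
$$g_k:(z_1,z_k)\mapsto\bigl(\tfrac12+\tfrac{5i}2-z_1,\ \tfrac i2-z_k\bigr)\qquad(3\le k\le n).$$
They generate a group $G_n\cong(\mathbb Z/2)^{n-1}$ preserving $\omega$ and $\Omega$. Let $Y_n\subset A_n/G_n$ be the quotient of the set where $G_n$ acts freely. It is a flat, noncompact Calabi–Yau manifold.

For $n\ge3$, inspecting signs gives two facts.

* The invariant holomorphic forms on $A_n$ are spanned by $1$ and $\Omega$.
* $H^2(A_n;\mathbb R)^{G_n}$ is spanned by the classes of the forms $dx_k\wedge dy_k$.

The non-free locus has real codimension at least $4$, so removing it does not change $H^2$. Hence the $dx_k\wedge dy_k$ also span $H^2(Y_n;\mathbb R)$.

### Its resolution

We use the iterated Borcea–Voisin construction, as in [CH]. Let $X_2$ be the Kummer surface resolving $A_2/G_2$. The map $z_1\mapsto\frac12+\frac{5i}2-z_1$ induces an involution $\iota_2$ of $X_2$ that negates $\Omega$. Its fixed locus is a nonempty smooth divisor.

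Given $(X_{k-1},\iota_{k-1})$, consider the involution $(\iota_{k-1},\,z_k\mapsto\frac i2-z_k)$ of $X_{k-1}\times E$. Blow up its smooth codimension-two fixed locus, and let $X_k$ be the quotient. Let $\iota_k$ be induced by $(\iota_{k-1},\mathrm{id})$.

In normal coordinates $(w_1,w_2)$ to the fixed locus, $X_k$ has transverse charts $(w_1^2,w_2/w_1)$ and $(w_2^2,w_1/w_2)$. These show that $X_k$ is smooth, that $\Omega$ extends without zeros, and that the fixed locus of $\iota_k$ is again a nonempty smooth divisor. We obtain a projective resolution $X_n\to A_n/G_n$ that is an isomorphism over $Y_n$.

Each $X_k$ is simply connected, by induction. Indeed, it is the quotient of a blow-up of $X_{k-1}\times\mathbb C$ by the discrete group generated by the involutions $(\iota_{k-1},\,z\mapsto\frac i2+m-z)$ with $m\in\mathbb Z[i]$. All of these have fixed points, so Armstrong's theorem [Ar] applies.

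For $n\ge3$, the first fact above shows that $X_n$ has no nonzero holomorphic $q$-forms with $0<q<n$. By the Beauville–Bogomolov decomposition, every Ricci-flat Kähler metric on $X_n$ has holonomy $SU(n)$.

### The Lagrangian

**Lemma 6.** *For $n\ge3$ there is a compact smooth domain $W\subset Y_n$ such that every closed 2-form on $Y_n$ is exact on $W$. It can be chosen so that, for every $\eta$, some special Lagrangian is $\eta$-twistable in $W$.*

*Proof.* First take $n=3$. Let $\hat L_\varepsilon$ and $\hat L_0$ be the preimages of $L_\varepsilon$ and $L_0$ under the triple cover $A_3\to\mathbb C^3/\mathbb Z[i]^3$. The preimage of $\Sigma_\varepsilon$ is ample, so $\hat L_\varepsilon$ is connected. Lift $F$, $U_j$ and $Q_j$ to the slab $\{|y_1|<\frac14\}\subset A_3$, and call the lifted 3-torus $\hat F$.

We check that passing to the quotient preserves the configuration.

* The three nontrivial elements of $G_3$ carry this slab to the slabs centred at $y_1=1,\frac52,\frac32$. So the slab embeds in $Y_3$.
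* The involution $g_2$ acts by $(u,v)\mapsto(\frac12-u,\frac12+i-v)$, so by (3) it preserves $\hat L_\varepsilon$ and $\hat L_0$. Its fixed points have $x_1,y_2\in\frac14+\frac12\mathbb Z$. By (5) they miss $\hat L_0$, and hence $\hat L_\varepsilon$ for small $\varepsilon$.
* The other two nontrivial elements move $\{y_3=0\}$ to $\{y_3=\frac12\}$. Hence $\hat L_\varepsilon/g_2$ embeds in $Y_3$, and $g_3\hat L_\varepsilon$ and $g_3\hat L_0$ miss the lifted tubes.
* The torus $g_3\hat F$ lies in $\{y_1=\frac52,\ x_2=0\}$, which misses $\hat L_0$. So $g_3\hat L_\varepsilon$ misses $\hat F$ for small $\varepsilon$.

Thus $\hat L_\varepsilon/g_2$ and the image of $\hat F$ are compact connected embedded special Lagrangians in $Y_3$. They meet in exactly the four points of Lemma 2, with the same tubes $U_j$ and tori $Q_j$ as before.

Joyce's theorem applies to them. For its compact ambient manifold, take $X_3$ with a Kähler form that equals the flat form outside a small neighbourhood of the exceptional divisors; the standard blow-up construction provides one. The proofs of Lemmas 3–5 now apply unchanged. They give $\eta$-twistable special Lagrangians in any neighbourhood of the image $Z_3\subset Y_3$ of $\hat L_0\cup\hat F$.

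For $n>3$, the product $Y_3\times\prod_{k\ge4}\{|y_k|<\frac14\}$ embeds in $Y_n$, since $g_k$ sends $y_k$ to $\frac12-y_k$. Multiply the Lagrangian and both paths by $T^{n-3}=\{y_4=\dots=y_n=0\}$. This preserves exactness, phases and the monodromy formula. We obtain $\eta$-twistable special Lagrangians in any neighbourhood of $Z_n=Z_3\times T^{n-3}$.

The set $Z_n$ is a compact polyhedron, formed by the images of finitely many affine tori. Each $dx_k\wedge dy_k$ vanishes on each of these tori. So $H^2(Y_n;\mathbb R)\to H^2(Z_n;\mathbb R)$ is zero. Choose a neighbourhood that deformation retracts onto $Z_n$, and let $W$ be a compact smooth domain inside it with $Z_n\subset\operatorname{int}W$. ∎

**Proof of Theorem B.** The class $[\omega]$ on $A_n$ is integral and invariant, so a positive multiple descends to an ample class on $A_n/G_n$. Thus $[\omega]$ determines a rational big and nef class on $X_n$, whose null locus lies in $X_n\setminus Y_n$.

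By Tosatti [To, Theorem 1.1], the Ricci-flat forms $\omega'$ along a path of ample classes tending to this class converge smoothly on compact sets off the null locus. Their limit is the pullback of the singular Ricci-flat metric on $A_n/G_n$ with continuous potentials. By uniqueness [EGZ], that metric is the flat orbifold metric.

Hence $\omega'\to\omega$ in $C^\infty(W)$, where $W$ is given by Lemma 6. The same lemma shows that $\omega'-\omega$ is exact on $W$. For $\omega'$ far enough along the path, Proposition 1 gives property $P_\eta$ for $(X_n,\omega',\Omega)$.

The closeness required in Proposition 1 is an open condition, and exactness on $W$ is automatic. So the conclusion also holds for all nearby Calabi–Yau structures on $X_n$. ∎

The isometry group of a compact simply connected Ricci-flat manifold is finite. So the Hamiltonian isotopic special Lagrangians in Theorem B fall into infinitely many congruence classes.

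## 7. Proof of Corollary C

1. A Lagrangian is *positive* if $\operatorname{Re}\Omega$ restricts to a volume form on it. The isotopies constructed for Theorem A have $|\theta|<\eta<\pi/2$. They therefore join distinct special Lagrangians within one component of Solomon's space. By [So], a geodesically connected component contains at most one special Lagrangian.

2. Take the family $S_s=N_{a+sb\beta}$ of Theorem B, and a loop $c$ in $N$ with $\beta(c)\ne0$. Since $X_n$ is simply connected, the corresponding loop in $S_0$ bounds a disc. Attach the cylinder swept out by this loop as the parameter goes from $0$ to $s$. This gives a disc with boundary on $S_s$, whose symplectic area is a nonconstant affine function of $s$.

   If $S_s$ is Hamiltonian isotopic to $S_0$, this area lies in the countable group of periods of the symplectic form on $H_2(X_n,S_0;\mathbb Z)$. So the set of such $s$ is countable. It is also dense in $[-1,1]$, and hence is not closed. ∎
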